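\documentclass[a4paper, 11pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath, amsthm, amssymb, mathtools}
\usepackage{geometry}
\usepackage{lmodern}
\usepackage[colorlinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Sch}{\mathcal{S}}
\newcommand{\dd}{\mathop{}\!\mathrm{d}}
\newcommand{\lrangle}[1]{\langle #1 \rangle}
\newcommand{\tp}[1]{{}^{\mathrm{t}} #1}
\DeclareMathOperator{\Tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Herm}{Herm}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Image}{im}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
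\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{example}[proposition]{Example}
\numberwithin{equation}{section}

\title{On the Archimedean smooth transfer of Jacquet and Rallis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove the smooth transfer conjecture of Jacquet and Rallis for the extension $\CC/\R$, in every rank and in both directions, for Schwartz functions as well as for compactly supported ones. The result covers: (i) the comparison of Lie algebras; (ii) the comparison for Bessel periods on $\U(n) \times \U(n+1)$; (iii) its Fourier--Jacobi analogue. This completes the work of W.\ Zhang, who settled the $p$-adic case, and of H.\ Xue, who proved that the transferable functions are dense. The main new ingredient is a uniform growth estimate for invariant distributions on a representation of a real reductive group, in terms of the Kempf--Ness set in the zero fiber of the moment map.
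\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

Let $H$ be a real reductive group acting on a smooth affine variety. The distributions which are invariant under $H$, or equivariant under a character, are the Archimedean constituents of a relative trace formula. They come in two families.
\begin{enumerate}
\item The \emph{relative characters} lie on the spectral side. For spherical subgroups they generate holonomic $D$-modules \cite{AGM16}, and W.-W.\ Li \cite{Li22} has shown that these modules are regular when the twisting characters are reductive. He starts from a bound on the characteristic variety in terms of the moment map, and arrives at a growth estimate for each individual distribution.

\item The \emph{orbital integrals} lie on the geometric side. To compare two trace formulas, and hence the relative characters of two different groups, one wants the two spaces of orbital integrals to coincide. This is the problem of \emph{smooth transfer}. By duality it is again a question of growth. However, the estimate must now be uniform in the distribution, and there is no holonomic system to rely on.
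\end{enumerate}

This article solves the second problem for the comparison proposed by Jacquet and Rallis \cite{JR11} for the Gan--Gross--Prasad conjecture. Over $p$-adic fields their transfer conjecture is a theorem of W.\ Zhang \cite{Zh14}, and at split places it is elementary. For $\CC/\R$, H.\ Xue \cite{Xu19} proved that the transferable functions form a dense subspace of the Schwartz space on either side. Density has sufficed for the global results of \cite{BLZZ21, BCZ22}, and it is the form of transfer used in the recent work \cite{BLX26}. To our knowledge, the conjecture itself has remained open in general rank.

\subsection*{Main results}
Let $n \geq 1$, and let $V$ range over the $n+1$ isometry classes of non-degenerate Hermitian spaces of dimension $n$. Put $S_m := \{ s \in \GL_m(\CC) : s\bar{s} = 1 \}$, and fix a unitary character $\mu$ of $\CC^\times$ extending the sign character of $\R^\times$. We consider three comparisons, in which $\GL_n(\R)$ acts on $Z$ and $\U(V)$ acts on $Z_V$:
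\[\begin{array}{c|c|c|c}
& Z & Z_V & \text{transfer factor } \Omega \\ \hline
\text{(L)} & \Mat_n(\R) \times \R^n \times \R_n & \Herm(V) \times V & \sgn\det(b, Ab, \ldots, A^{n-1}b) \\
\text{(B)} & S_{n+1} & \U(V \oplus \CC e) & \mu(\det(e, se, \ldots, s^n e)) \\
\text{(FJ)} & S_n \times \R^n \times \R_n & \U(V) \times V & \mu(\det(b, Ab, \ldots, A^{n-1}b))
\end{array}\]
In (L) and (FJ) the points are triples $(A, b, c)$ made of a matrix, a column and a row, with $c = b^*$ on $Z_V$. In (B) they are matrices $s = \bigl(\begin{smallmatrix} A & b \\ c & d \end{smallmatrix}\bigr)$, and $e$ is the last basis vector, of norm one. The comparison (FJ) arises from the trace formula of Y.\ Liu \cite{Liu14}.

A point is \emph{regular semisimple} if $\det(cA^{i+j}b)_{0 \leq i, j < n} \neq 0$. Put $Z' := \bigsqcup_V Z_V$. Functions $f$ on $Z$ and $f'$ on $Z'$ are said to \emph{match} if
\begin{equation}\label{eqn:matching-intro}
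\Omega(z) \int_{\GL_n(\R)} f(zh) \sgn(\det h) \dd h = \int_{\U(V)} f'(z' h) \dd h
\end{equation}
whenever $z \in Z$ and $z' \in Z_V$ are regular semisimple and conjugate under $\GL_n(\CC)$.

\begin{theorem}\label{prop:main}
In each of the cases \textup{(L)}, \textup{(B)} and \textup{(FJ)}, every $f \in \Sch(Z)$ matches some $f' \in \Sch(Z')$, and every $f' \in \Sch(Z')$ matches some $f \in \Sch(Z)$. The same holds with $C^\infty_c$ in place of $\Sch$.
\end{theorem}

The analytic input is Theorem \ref{prop:growth}, which concerns any volume-preserving representation $X$ of a real reductive group. Test an invariant tempered distribution against the Gaussian wave packets centered at the points of $T^* X$. The theorem says that its growth on all of $T^* X$ is controlled, up to a fixed polynomial loss, by its growth near the \emph{Kempf--Ness set}. This set consists of the zeros of the moment map which have minimal length in their orbits.

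We combine this with the three steps of Zhang's $p$-adic proof, in the following forms.
\begin{itemize}
\item By descent and induction on $n$, compactly supported functions off the null cone are transferable. The slices go back to Rallis--Schiffmann \cite{RS07}; see also \cite{Zh14, CZ21}.
\item Matching is preserved by two Weil representations of $\SL_2$. This is Zhang's theorem on partial Fourier transforms \cite{Zh14, Zh21}. We give a proof of the version we need.
\item The last step in \cite{Zh14} is Aizenbud's uncertainty principle \cite{Ai13}. Over $\R$ such a vanishing statement yields density only. Here we show that the Weil representations move every nonzero point of the Kempf--Ness set off the null cone. Theorem \ref{prop:growth} then implies that the transferable functions form a \emph{closed subspace of finite codimension}. The codimension is zero by the trace of a commutator.
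\end{itemize}
The proof does not use the results of \cite{Li22, Xu19, Zh14}. Since it goes through the open mapping theorem, it gives no formula for the transfer.

\subsection*{Applications}
Matching induces a topological isomorphism between the two Fr\'echet spaces of orbital integrals. Dually, every tempered distribution in the weak closure of the span of the regular semisimple orbital integrals has a unique transfer of the same kind (Corollary \ref{prop:distributions}). Identities stated for matching functions, such as Beuzart-Plessis' identities between relative characters \cite{BP21}, now apply to every test function.

\subsection*{Structure of this article}
In \S\ref{sec:orbital} we express matching in terms of direct images of measures. The next two sections deal with general representations: \S\ref{sec:supports} passes from Schwartz functions to compactly supported ones, and \S\ref{sec:growth} proves the growth estimate and a closed range theorem. The three steps listed above occupy \S\ref{sec:descent}, \S\ref{sec:flows} and \S\ref{sec:moment}. The case (L) is completed in \S\ref{sec:proof}, and the other cases are deduced in \S\ref{sec:groups}.

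\subsection*{Conventions}
\begin{itemize}
\item The groups $\GL_n$ and $\U(V)$ act on the right. Columns form $\R^n$ or $\CC^n$, and rows form $\R_n$ or $\CC_n$. Hermitian forms are linear in the first variable, $b^* := \lrangle{\cdot, b}$, and $\Herm(V)$ is the space of self-adjoint operators.
\item $\Sch(X)$ is the Fr\'echet space of complex-valued Schwartz functions. For real algebraic manifolds it is understood as in \cite{AG08}. Real vector spaces carry Lebesgue measures.
\item We write $u \ll v$ if $u \leq Cv$ for some constant $C$.
\end{itemize}

\section{Orbital integrals and matching}\label{sec:orbital}
Let $\GL_n(\CC)$ act on $\mathbf{X}_n := \Mat_n(\CC) \times \CC^n \times \CC_n$ by $(A, b, c)h = (h^{-1}Ah, h^{-1}b, ch)$. For $x = (A, b, c)$ put
\begin{gather*}
\pi(x) := (\Tr A, \ldots, \Tr A^n, cb, cAb, \ldots, cA^{n-1}b), \\
\Delta_r(x) := \det(cA^{i+j}b)_{0 \leq i, j < r}, \qquad \Lambda(x) := \det(b, Ab, \ldots, A^{n-1}b).
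\end{gather*}
By the first fundamental theorem \cite{Pr76}, the invariants of several matrices, columns and rows are generated by the traces of words in the matrices and by the products (row)(word)(column). Hence the components of $\pi$ generate the invariants on $\mathbf{X}_n$. To give $\pi(x)$ is the same as to give the polynomials
\[ P_x := \det(T - A), \qquad R_x := P_x \cdot c(T - A)^{-1}b. \]

We use the following \emph{real forms} of $\mathbf{X}_n$. Each comes with a group $H$, a function $\omega$ and a character $\eta$ of $H$ such that $\omega(xh) = \eta(h)\omega(x)$.
\begin{itemize}
\item The space $X_n$ of real triples, with $H = \GL_n(\R)$, $\omega = \sgn \Lambda$ and $\eta = \sgn\det$.
\item The spaces $X_V := \{ (A, b, b^*) : A \in \Herm(V), \; b \in V \}$, with $H = \U(V)$, $\omega = 1$ and $\eta = 1$. Here $V = \CC^n$ and $\lrangle{u, v} = \tp{\bar{v}} J u$, where $J$ is diagonal with entries $\pm 1$.
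\end{itemize}
Put $X'_n := \bigsqcup_V X_V$; on this space $H$ depends on the component. The map $\pi$ sends both $X_n$ and $X'_n$ to $\R^{2n}$.

\begin{lemma}\label{prop:orbits}
Over every $a \in \R^{2n}$ with $\Delta_n(a) \neq 0$, the fiber of $\pi$ in $X_n$ is a single free $H$-orbit, and so is the fiber in $X'_n$. The map $\pi$ is submersive along these fibers. For a Schwartz function $f$ on either side, the integral
\[ O(a, f) := \int_H (\omega f)(xh) \dd h, \qquad \pi(x) = a, \]
converges and is continuous in $a$. With suitable Lebesgue measures, $\pi_*(\omega f \dd x) = O(a, f) \dd a$.
\end{lemma}
\begin{proof}
Suppose $\Lambda(x) \neq 0$. In the basis $b, \ldots, A^{n-1}b$, the triple $x$ becomes a triple $\sigma(a)$ which depends only on $a = \pi(x)$, and does so polynomially. Thus $(a, h) \mapsto \sigma(a)h$ is an isomorphism from $\CC^{2n} \times \GL_n(\CC)$ onto $\{\Lambda \neq 0\}$, defined over $\R$. If $x \in X_V$, the Gram matrix of this basis is $(cA^{i+j}b)$. Conversely, for real $a$ with $\Delta_n(a) \neq 0$, this matrix defines a Hermitian form for which $\sigma(a)$ is a Hermitian triple. The first two assertions follow.

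The entries of $h^{\pm 1}$ can be read off from the columns $A^i b$ and the rows $cA^i$ of $x$ and of $xh$. So they are bounded by a polynomial in $xh$, locally uniformly in $x$. This gives convergence and continuity.

The translation-invariant volume form of $\mathbf{X}_n$ is $\GL_n(\CC)$-invariant. It therefore pulls back to $j(a) \dd a \wedge \dd h$, where $j$ is a polynomial without zeros, i.e.\ a constant. Restricting to the real forms gives the last assertion.
\end{proof}

Denote by $X_{n,0}$ and $X'_{n,0}$ the subspaces defined by $\Tr A = 0$, with the restrictions of $\pi$ and $\omega$. By a \emph{pair} $(X, X')$ we mean a finite product of pairs of the forms $(X_n, X'_n)$, $(X_{n,0}, X'_{n,0})$ and $(\R, \R)$. On $\R$ we take $H = 1$, $\pi = \mathrm{id}$ and $\omega = 1$, and on a product we take the products of these data.

\begin{definition}\label{def:matching}
Two functions $f \in \Sch(X)$ and $f' \in \Sch(X')$ \emph{match}, or are \emph{transfers} of each other, if $\pi_*(\omega f \dd x) = \pi_*(\omega f' \dd x)$. We say \emph{transfer holds} for $(X, X')$ if every Schwartz function on either side has a transfer.
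\end{definition}

By Lemma \ref{prop:orbits} this agrees with \eqref{eqn:matching-intro} in the case (L). Likewise, on $(X_n \times \R^m, X'_n \times \R^m)$ it means that the orbital integrals agree for every value of the parameter in $\R^m$. The matching couples $(f, f')$ form a closed subspace of $\Sch(X) \times \Sch(X')$. It is stable under simultaneous dilation by positive numbers, and under multiplication by $\chi \circ \pi$ when $\chi$ is a polynomial or a compactly supported smooth function.

\begin{lemma}\label{prop:product}
If transfer holds for two pairs, it holds for their product.
\end{lemma}
\begin{proof}
A Schwartz function on a product can be written as $\sum_k c_k f_k \otimes g_k$, where $\sum_k |c_k| < \infty$ and $f_k, g_k \to 0$; see \cite[Theorems 45.1 and 51.6]{Tr67}. By the open mapping theorem there are transfers $f'_k, g'_k$ which also tend to zero. Take $\sum_k c_k f'_k \otimes g'_k$.
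\end{proof}

\begin{remark}\label{rem:trace}
The map $((A, b, c), t) \mapsto (A + t, b, c)$ identifies $(X_{n,0} \times \R, X'_{n,0} \times \R)$ with $(X_n, X'_n)$. It preserves $\omega$, and translates the variable of $P_x$ and $R_x$ by $t$. Hence it preserves matching.

For any pair $(X, X')$, two functions on $X \times \R$ and $X' \times \R$ match if and only if their integrals along $\R$ against every $\varphi \in \Sch(\R)$ match. In that case their integrals against $\varphi = 1$ match as well.
\end{remark}

\section{Compact supports}\label{sec:supports}
In this section and the next, $X = \R^d$ with $d \geq 1$, and $u \cdot v$ is the standard inner product, extended bilinearly to $\CC^d$. Let $\mathfrak{h} \subset \mathfrak{sl}_d(\R)$ be a subalgebra stable under transposition. Thus $\mathfrak{h} = \mathfrak{k} \oplus \mathfrak{p}$, where $\mathfrak{k}$ consists of skew matrices and $\mathfrak{p}$ of symmetric ones. We assume that $\mathfrak{h}_{\CC}$ is the Lie algebra of a connected reductive subgroup $\mathbf{H} \subset \SL_d(\CC)$, and write $H^\circ$ for the group generated by $\exp \mathfrak{h}$.

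\begin{example}\label{eg:Euclidean}
Each component of each pair in \S\ref{sec:orbital} is of this kind. Indeed, use the norm $|x|^2 = \Tr(A \, \tp{\bar{A}}) + |b|^2 + |c|^2$. The adjoint of the action of a matrix $Y$ is the action of $\tp{\bar{Y}}$, and both $\mathfrak{gl}_n(\R)$ and $\mathfrak{u}(V)$ are stable under $Y \mapsto \tp{\bar{Y}}$.
\end{example}

Suppose $x \in X$ satisfies $Yx \cdot x = 0$ for all $Y \in \mathfrak{p}$. Then $x$ is a critical point of the Hermitian norm on its $\mathbf{H}$-orbit, so this orbit is closed by the theorem of Kempf and Ness \cite{KN79}. As invariants separate closed orbits, we obtain the following fact.

\begin{lemma}[Kempf--Ness]\label{prop:KN}
If $Yx \cdot x = 0$ for all $Y \in \mathfrak{p}$, and all homogeneous invariants of positive degree vanish at $x$, then $x = 0$.
\end{lemma}

Let $\pi: X \to \R^m$ be given by homogeneous generators of the invariants, of positive degree.

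\begin{proposition}\label{prop:compact}
Let $f \in \Sch(X)$ be such that $\pi(\Supp f)$ is bounded. There exists $g \in C^\infty_c(X)$ such that $\int uf \dd x = \int ug \dd x$ for every bounded $H^\circ$-invariant Borel function $u$.
\end{proposition}
\begin{proof}
Let $Y_1, \ldots, Y_l$ be a basis of $\mathfrak{p}$ and put $m_i(x) := Y_i x \cdot x$. Choose a bounded open set $C \supset \pi(\Supp f)$. There exist $R, \epsilon > 0$ such that $\sum_i m_i(x)^2 \geq \epsilon |x|^4$ on
\[ U := \{ x : \pi(x) \in C, \; |x| > R \}, \]
since otherwise the vectors $x/|x|$ would accumulate at a point contradicting Lemma \ref{prop:KN}. Consider the vector field
\[ v(x) := \frac{|x|^2}{\sum_i m_i(x)^2} \sum_i m_i(x) Y_i x \]
on $U$. Its flow $\gamma_t$ preserves the $H^\circ$-orbits, and $|\gamma_t(x)| = e^t |x|$ because $v(x) \cdot x = |x|^2$. For $t \geq 0$ it is thus a diffeomorphism from $U$ onto $U \cap \{|x| > e^t R\}$. As $v$ is homogeneous of degree one, its derivatives of positive order are bounded on $U$. By Gronwall's inequality, the derivatives of $\gamma_t$ of order $k \geq 1$ are $O(e^{C_k t})$.

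Use a radial partition of unity to write $f = f_0 + \sum_{j \geq 1} f_j$. Here $f_0 \in C^\infty_c(X)$, the function $f_j$ is supported in $U \cap \{ 2e^j R \leq |x| \leq 20 e^j R \}$, and $\|f_j\|_{C^k} = O(e^{-Mj})$ for all $k$ and $M$. Put
\[ g := f_0 + \sum_{j \geq 1} (f_j \circ \gamma_j) \, |\det \dd\gamma_j|. \]
The terms of the series are supported in $\{|x| \leq 20R\}$, and it converges in every $C^k$. Since $u \circ \gamma_j = u$, the required identity is a change of variables.
\end{proof}

\begin{corollary}\label{prop:compact-transfer}
Suppose transfer holds for a pair $(X, X')$, and let $\mathcal{U}$ be an open subset of the target of $\pi$. Then every function in $C^\infty_c(\pi^{-1}\mathcal{U})$, on either side, has a transfer in $C^\infty_c(\pi^{-1}\mathcal{U})$.
\end{corollary}
\begin{proof}
Given $f$, choose $\chi \in C^\infty_c(\mathcal{U})$ equal to $1$ on $\pi(\Supp f)$. Multiply a transfer of $f$ by $\chi \circ \pi$, apply Proposition \ref{prop:compact} on each component, and multiply by $\chi \circ \pi$ again. Each step preserves matching, as $\omega$ and $\pi$ are $H^\circ$-invariant.
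\end{proof}

\section{Growth of invariant distributions}\label{sec:growth}
Retain the setting of \S\ref{sec:supports}. An element $Y \in \mathfrak{h}$ acts on $\Sch(X)$ by the vector field $\partial_Y := Yy \cdot \partial_y$. A tempered distribution is called \emph{invariant} if it annihilates the span $\mathfrak{h}\Sch(X)$ of all $\partial_Y f$.

Identify $(x, \xi) \in T^* X = \R^d \times \R^d$ with $z = (x + i\xi)/\sqrt{2} \in \CC^d$. The \emph{wave packet} at $z$ is
\[ \phi_z(y) := \exp\left( i\xi \cdot y - \tfrac{1}{2}|y - x|^2 \right). \]
For a tempered distribution $\lambda$ and an integer $s \geq 0$, put
\[ \|\lambda\|_s := \sup_{z \in \CC^d} (1 + |z|)^{-s} |\lambda(\phi_z)|. \]
This is finite for large $s$. Every $f \in \Sch(X)$ equals a constant times $\int (f, \phi_z)_{L^2} \, \phi_z \dd z$. The coefficients decay rapidly in $z$, with bounds given by Schwartz semi-norms of $f$; see \cite[\S 11.2]{Gr01}. Hence the ball $\{ \|\lambda\|_s \leq 1 \}$ is equicontinuous. Every sequence in it has a subsequence converging uniformly on compact subsets of $\Sch(X)$, and therefore converging for $\|\cdot\|_{s+1}$.

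Choose bases $\mathcal{B}_{\mathfrak{p}}$ of $\mathfrak{p}$ and $\mathcal{B}_{\mathfrak{k}}$ of $\mathfrak{k}$, and define
\[ \theta(z) := \sum_{Y \in \mathcal{B}_{\mathfrak{p}}} |Yz \cdot z|^2 + \sum_{Y \in \mathcal{B}_{\mathfrak{k}}} |Yz \cdot \bar{z}|^2, \qquad \Gamma_\delta := \left\{ z \in \CC^d : \theta(z) \leq \delta |z|^4 \right\}. \]
The sets $\Gamma_\delta$ are stable under multiplication by complex scalars. We call $\Gamma_0$ the \emph{Kempf--Ness set}. In real terms it is defined by
\begin{equation}\label{eqn:KN-set}
Yx \cdot \xi = 0 \quad (Y \in \mathfrak{h}), \qquad Yx \cdot x = Y\xi \cdot \xi \quad (Y \in \mathfrak{p}).
\end{equation}
The first condition is the vanishing of the moment map. The second is the first hypothesis of Lemma \ref{prop:KN} for the representation $T^* X$, on which $Y$ acts by $(x, \xi) \mapsto (Yx, -\tp{Y}\xi)$.

\begin{theorem}\label{prop:growth}
For every $\delta > 0$ there is an integer $s_0 \geq 0$ with the following property. For every integer $s \geq 0$ there exists $C_s$ such that all invariant tempered distributions $\lambda$ satisfy
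\[ \|\lambda\|_{s + s_0} \leq C_s \sup\left\{ (1 + |z|)^{-s} |\lambda(\phi_z)| : z \in \Gamma_\delta \text{ or } |z| \leq 1 \right\}. \]
\end{theorem}
\begin{proof}
It suffices to bound $\|\lambda\|_{s + s_0}$ when the supremum is at most $1$. The Bargmann transform of $\lambda$ is the entire function
\[ F(z) := \lambda(e_z), \qquad e_z(y) := \exp\left( -\tfrac{1}{2} y \cdot y + \sqrt{2}\, z \cdot y - \tfrac{1}{2} z \cdot z \right). \]
It satisfies $|F(z)| = e^{|z|^2/2} |\lambda(\phi_z)|$. For $Y \in \mathfrak{p}$ put $q_Y(z) := Yz \cdot z$. As $\Tr Y = 0$, differentiation gives $2\partial_Y e_z = (q_Y(z) - q_Y(\partial_z)) e_z$. For $Y \in \mathfrak{k}$ it gives $\partial_Y e_z = -(Yz \cdot \partial_z) e_z$. Write $F = \sum_k F_k$ as a sum of homogeneous polynomials, with $F_k = 0$ for $k < 0$. The invariance of $\lambda$ implies
\begin{equation}\label{eqn:recursion}
q_Y(\partial) F_k = q_Y F_{k-4} \quad (Y \in \mathfrak{p}), \qquad (Yz \cdot \partial) F_k = 0 \quad (Y \in \mathfrak{k}).
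\end{equation}
Let $\dd\nu := \pi^{-d} e^{-|z|^2} \dd z$ and let $\|\cdot\|$ be the norm of $L^2(\nu)$. On holomorphic polynomials, $z_j$ and $\partial_j$ are mutually adjoint. Set
\[ \Sigma_k := \sum_{j \leq k} (j+1) \|F_j\|^2 . \]

\emph{Step 1: outside $\Gamma_\delta$.} Let $Y \in \mathcal{B}_{\mathfrak{p}}$. The commutator $[q_Y(\partial), q_Y] = 4Y^2 z \cdot \partial + 2\Tr Y^2$ has norm $\ll k+1$ on the homogeneous polynomials of degree $k$. Hence \eqref{eqn:recursion} gives
\[ \|q_Y F_k\|^2 \leq \|q_Y(\partial) F_k\|^2 + C(k+1)\|F_k\|^2 = \|q_Y F_{k-4}\|^2 + C(k+1) \|F_k\|^2 . \]
By iteration, $\|q_Y F_k\|^2 \leq C\Sigma_k$.

Let $Y \in \mathcal{B}_{\mathfrak{k}}$. The vector field $Yz \cdot \partial_z$ has zero divergence and kills $|F_k|^2$. Apply it to $|F_k|^2 \, (Y\bar{z} \cdot z) \, e^{-|z|^2}$ and integrate. The result is
\[ \int |Yz \cdot \bar{z}|^2 |F_k|^2 \dd\nu = \int |Yz|^2 |F_k|^2 \dd\nu \ll (k+1) \|F_k\|^2 . \]
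Altogether $\int \theta |F_k|^2 \dd\nu \ll \Sigma_k$. On the other hand, polar coordinates give
\[ \int_{\CC^d \smallsetminus \Gamma_\delta} \theta |F_k|^2 \dd\nu \geq \delta \int_{\CC^d \smallsetminus \Gamma_\delta} |z|^4 |F_k|^2 \dd\nu = \delta (k+d)(k+d+1) \int_{\CC^d \smallsetminus \Gamma_\delta} |F_k|^2 \dd\nu . \]
So there is an integer $N \geq 1$, independent of $s$, $k$ and $\lambda$, such that
\begin{equation}\label{eqn:outside}
\int_{\CC^d \smallsetminus \Gamma_\delta} |F_k|^2 \dd\nu \leq \frac{N}{(k+1)^2} \Sigma_k .
\end{equation}

\emph{Step 2: inside $\Gamma_\delta$.} From now on the constants may depend on $s$. Let $u \in \Gamma_\delta$ be a unit vector. Cauchy's inequality on the circle of radius $\sqrt{k+1}$ in $\CC u \subset \Gamma_\delta$ gives $|F_k(u)|^2 \ll e^k (k+1)^{s-k}$. Since $\int |z|^{2k} \dd\nu \leq k! \, (k+1)^{d-1}$, Stirling's formula yields
\begin{equation}\label{eqn:inside}
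\int_{\Gamma_\delta} |F_k|^2 \dd\nu \ll (k+1)^{s+d} .
\end{equation}

\emph{Step 3: summation.} Add \eqref{eqn:outside} and \eqref{eqn:inside}, and multiply by $k+1$. We obtain
\[ \left( 1 - \frac{N}{k+1} \right) \Sigma_k \leq \Sigma_{k-1} + C(k+1)^{s+d+1} . \]
For $k \geq N$ the factor on the left is $w_{k-1}/w_k$, where $w_k := \binom{k+1}{N}$ and $w_{k-1} \geq 1$. Thus $\Sigma_k / w_k \leq \Sigma_{k-1}/w_{k-1} + C(k+1)^{s+d+1}$. The bound on the unit ball gives $\Sigma_{N-1} \ll 1$. Hence $\Sigma_k \ll (k+1)^{s+d+N+2}$ for all $k$.

Put $s_0 := d + N + 3$. The reproducing kernel in degree $k$ gives $|F_k(z)|^2 \leq \|F_k\|^2 |z|^{2k}/k!$. By the Cauchy--Schwarz inequality,
\[ |F(z)|^2 \ll \sum_k (k+1)^2 |F_k(z)|^2 \ll \sum_k (k+1)^{s+s_0} \frac{|z|^{2k}}{k!} \ll (1 + |z|)^{2(s+s_0)} e^{|z|^2}, \]
which is the assertion.
\end{proof}

\begin{remark}
When $\mathfrak{p} = 0$, Step 1 is the familiar concentration of invariant holomorphic sections near the zeros of the moment map; cf.\ \cite{GS82}. For noncompact groups, $|z|^2$ plays the role of an escape function in the sense of \cite{FS11}.
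\end{remark}

\begin{theorem}\label{prop:closed-range}
Let $E$ be a Fr\'echet space and $\Phi: E \to \Sch(X)$ a continuous linear map whose image contains the closure $\mathcal{K}$ of $\mathfrak{h}\Sch(X)$. Suppose there are $\delta > 0$ and a bounded family $(r_z)_{z \in \Gamma_\delta}$ in $\Sch(X)$ with the following property: for every continuous semi-norm $p$ on $E$, one can write
\[ \phi_z = \Phi(v_z) + r_z \qquad (z \in \Gamma_\delta) \]
with $p(v_z)$ bounded by a polynomial in $|z|$. Then $\Image\Phi$ is closed and of finite codimension.
\end{theorem}
\begin{proof}
Fix $p$. For invariant $\lambda$ put $p^*(\lambda) := \sup\{ |\lambda(\Phi v)| : p(v) \leq 1 \} \in [0, \infty]$. For each $s'$ we have $|\lambda(r_z)| \ll \|\lambda\|_{s'}$, and the same bound holds for $|\lambda(\phi_z)|$ when $|z| \leq 1$. Theorem \ref{prop:growth} therefore provides an $s$, depending only on $p$, such that
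\begin{equation}\label{eqn:a-priori}
\|\lambda\|_s \leq C_{s'} \left( p^*(\lambda) + \|\lambda\|_{s'} \right) \qquad \text{for every } s'.
\end{equation}
In particular $\|\lambda\|_s$ is finite whenever $p^*(\lambda)$ is.

The annihilator $\mathcal{L}$ of $\Image\Phi$ consists of invariant distributions with $p^*(\lambda) = 0$. On $\mathcal{L}$ the norm $\|\cdot\|_s$ is thus finite and equivalent to $\|\cdot\|_{s+1}$. Its unit ball is then precompact, so $\dim \mathcal{L} < \infty$.

Assume first that $\mathcal{L} = 0$. We claim that $\|\lambda\|_s \ll p^*(\lambda)$. If not, there are invariant $\lambda_j$ with $\|\lambda_j\|_s = 1$ and $p^*(\lambda_j) \to 0$. A subsequence converges for $\|\cdot\|_{s+1}$. Its limit lies in $\mathcal{L}$, so it is zero. This contradicts \eqref{eqn:a-priori} with $s' = s+1$.

The claim shows that the polar of the image of $\{p \leq 1\}$ in $\Sch(X)/\mathcal{K}$ is equicontinuous. By the bipolar theorem, the closure of that image is a neighborhood of zero. This holds for every $p$, so $E \to \Sch(X)/\mathcal{K}$ is surjective by the Banach--Schauder argument. Hence $\Phi$ is surjective.

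In general, choose a finite-dimensional $E_0 \subset \Sch(X)$ in perfect duality with $\mathcal{L}$. The case just treated applies to $E \oplus E_0$, and gives $\Image\Phi + E_0 = \Sch(X)$. It follows that $\Image\Phi$ is the annihilator of $\mathcal{L}$.
\end{proof}

\section{Descent}\label{sec:descent}
We return to the spaces of \S\ref{sec:orbital}. Write $\mathcal{N} := \pi^{-1}(0)$ for the null cone, on either side.

For a manifold $U$, let $\mathcal{D}(U)$ be the space of smooth compactly supported measures. The direct image under a surjective submersion is a surjection between such spaces. If $U$ is equipped with a continuous map $\pi$ and a bounded Borel function $\omega$, put
\[ \mathcal{M}(U) := \{ \pi_*(\omega\alpha) : \alpha \in \mathcal{D}(U) \}. \]

\begin{lemma}\label{prop:slice}
Let $U$ and $U'$ be so equipped, with $\pi$ valued in the same space $\mathcal{U}$, and suppose $\mathcal{M}(U) = \mathcal{M}(U')$. Let $j: U \to X_n$ and $j: U' \to X'_n$ be smooth, and let $\iota: \mathcal{U} \to \R^{2n}$ be continuous. Assume that on both sides
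\begin{enumerate}
\item[\textup{(i)}] $\pi \circ j = \iota \circ \pi$;
\item[\textup{(ii)}] the map $m(y, h) := j(y)h$ is a submersion;
\item[\textup{(iii)}] $\omega \circ j = \varepsilon\omega$ almost everywhere, for a locally constant sign $\varepsilon$.
\end{enumerate}
Then $\mathcal{M}(j(U)H) = \mathcal{M}(j(U')H)$.
\end{lemma}
\begin{proof}
For $\alpha \in \mathcal{D}(U \times H)$, let $\bar{\alpha} \in \mathcal{D}(U)$ be the direct image of $\varepsilon(y)\eta(h)\alpha$. Then $\pi_*(\omega \, m_* \alpha) = \iota_* \pi_*(\omega\bar{\alpha})$. As $\alpha$ varies, $m_* \alpha$ runs over $\mathcal{D}(j(U)H)$ and $\bar{\alpha}$ runs over $\mathcal{D}(U)$. Hence $\mathcal{M}(j(U)H) = \iota_* \mathcal{M}(U)$. The same argument applies to $U'$.
\end{proof}

\begin{proposition}\label{prop:descent}
Suppose transfer holds for $(X_r, X'_r)$ whenever $1 \leq r < n$. Then every function in $C^\infty_c(X_{n,0} \smallsetminus \mathcal{N})$ or $C^\infty_c(X'_{n,0} \smallsetminus \mathcal{N})$ has a transfer.
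\end{proposition}
\begin{proof}
We first show that each of the following conditions on $x$ defines open subsets of $X_n$ and $X'_n$ with the same space $\mathcal{M}$.

\emph{(a) $\Delta_r(x) \neq 0$, for a given $1 \leq r \leq n$.} For $r = n$, both spaces equal $\mathcal{D}(\{\Delta_n \neq 0\})$ by Lemma \ref{prop:orbits}. Let $r < n$. Take $x_1 = (A_1, b_1, c_1) \in \mathbf{X}_r$ with $\Delta_r(x_1) \neq 0$, and $x_2 = (A_2, b_2, c_2) \in \mathbf{X}_{n-r}$. There are a unique row $u$ and a unique column $w$ such that $uA_1^i b_1$ and $c_1 A_1^i w$ vanish for $i < r-1$ and equal $1$ for $i = r-1$. Put
\[ j(x_1, x_2) := \left( \begin{pmatrix} A_1 & w c_2 \\ b_2 u & A_2 \end{pmatrix}, \begin{pmatrix} b_1 \\ 0 \end{pmatrix}, (c_1, 0) \right). \]
This sends real triples to real triples. On $X_{V_1} \times X_{V_2}$ we have $u = w^*$, so $j$ takes values in $X_{V_1 \oplus V_2}$. Let $U \subset X_r \times X_{n-r}$ and $U' \subset X'_r \times X'_{n-r}$ be defined by $\Delta_r(x_1) \neq 0$. By Lemma \ref{prop:product} and Corollary \ref{prop:compact-transfer} we have $\mathcal{M}(U) = \mathcal{M}(U')$.

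Condition (i) holds because $\pi \circ j$ is a morphism invariant under $\GL_r(\CC) \times \GL_{n-r}(\CC)$. Next, any $x$ with $\Delta_r(x) \neq 0$ determines a decomposition
\[ \CC^n = V_1 \oplus V_2, \qquad V_1 := \sum_{i < r} \CC A^i b, \quad V_2 := \bigcap_{i < r} \ker(cA^i), \]
which is real on $X_n$ and orthogonal on $X_V$. The lower left block of $A$ kills $A^i b$ for $i < r-1$, and the upper right block is killed by $cA^i$ for $i < r-1$. Hence $j$ is an isomorphism onto a fiber of the equivariant map $x \mapsto (V_1, V_2)$, whose target is homogeneous. This proves (ii), and shows that $j(U)H$ and $j(U')H$ are the sets defined by $\Delta_r \neq 0$. Finally, $A^{r+k}b$ is congruent to $A_2^k b_2$ modulo $V_1$ and $b_2, \ldots, A_2^{k-1}b_2$. Thus
\begin{equation}\label{eqn:Lambda-a}
\Lambda(j(x_1, x_2)) = \Lambda(x_1)\Lambda(x_2),
\end{equation}
which gives (iii).

\emph{(b) $P_x$ is a product of coprime real polynomials of given degrees $r, n-r > 0$.} On the set where $P_{x_1}$ and $P_{x_2}$ are coprime, let $j(x_1, x_2) := x_1 \oplus x_2$, with block diagonal $A$. The equality $\mathcal{M}(U) = \mathcal{M}(U')$ and condition (i) follow as in (a). Condition (ii) holds because $[\mathfrak{gl}_n, A]$ contains the off-diagonal blocks. To compute $\Lambda$, replace the monomials $T^{r+k}$ by $T^k P_{x_1}$. This gives
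\begin{equation}\label{eqn:Lambda-b}
\Lambda(x_1 \oplus x_2) = \det P_{x_1}(A_2) \cdot \Lambda(x_1)\Lambda(x_2),
\end{equation}
whence (iii). Every $x$ satisfying (b) is conjugate to a point in the image of $j$. Indeed, the kernels of the two factors of $P_x(A)$ are complementary, and they are orthogonal in the Hermitian case.

\emph{(c) $P_x$ has no real root.} Here $n = 2r$. Let $U = U'$ be the set of $y \in \mathbf{X}_r$ whose matrix has all its eigenvalues in the upper half-plane, viewed as a real manifold. Equip $\CC^r \oplus \CC^r$ with the real structure $(u, v) \mapsto (\bar{v}, \bar{u})$ on one side, and with the Hermitian form of matrix $\bigl(\begin{smallmatrix} 0 & 1 \\ 1 & 0 \end{smallmatrix}\bigr)$ on the other. Define respectively
\[ j(y) := y \oplus \bar{y}, \qquad j(y) := y \oplus \tp{\bar{y}}, \qquad \text{where } \tp{(A, b, c)} := (\tp{A}, \tp{c}, \tp{b}). \]
Grouping the generalized eigenspaces by half-planes shows that every $x$ satisfying (c) is conjugate to some $j(y)$. The two maps $\pi \circ j$ coincide. Take this map as $\pi$ on $U$ and $U'$, with $\omega = 1$ and $\iota = \mathrm{id}$. Condition (ii) holds since both maps $j$ are real forms of the one in (b). By \eqref{eqn:Lambda-b}, on the first side $\Lambda(j(y))$ is $|\Lambda(y)|^2$ times a continuous function without zeros. This gives (iii).

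These open sets cover the complement of $\mathcal{N} \times \R$, in the notation of Remark \ref{rem:trace}. Indeed, suppose some $cA^k b$ is nonzero, and take $k$ minimal. Then $k < n$ and $\Delta_{k+1} = \pm(cA^k b)^{k+1} \neq 0$. If all $cA^k b$ vanish and $x \notin \mathcal{N} \times \R$, then $P_x$ is not a power of a linear polynomial, so (b) or (c) holds.

Now let $f$ be as in the statement, and pick $\varphi \in C^\infty_c(\R)$ of integral one. By a partition of unity, $f \otimes \varphi$ has a compactly supported transfer. Integrate it along $\R$.
\end{proof}

\section{Schr\"odinger flows}\label{sec:flows}
The quadratic forms $Q_1 := \Tr A^2$ and $Q_2 := 2cb$ are real on each real form. They are non-degenerate in the variables $A$ and $(b, c)$ respectively. If $Q_j = \sum_k \pm y_k^2$ in real coordinates, put $\Box_j := \sum_k \pm \partial_k^2$. For instance $\Box_2 = 2\sum_k \partial_{b_k}\partial_{c_k}$. The Fourier multipliers
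\[ W_j(t) := \exp(it\Box_j/2), \qquad t \in \R, \]
form differentiable one-parameter groups on the Schwartz space. They commute with $H$ and are equal to their transposes. The same definitions apply on the subspaces $\Tr A = 0$.

\begin{lemma}\label{prop:Gaussian}
In any real form, fix the matrix $A$. Let $B$ be a real polynomial in $A$ such that $1 + tB$ is invertible, and put $B_t := B(1+tB)^{-1}$. As tempered distributions in $(b, c)$,
\[ W_2(t)\left( \omega e^{icBb} \right) = \det(1 + tB)^{-1} \, \omega e^{icB_t b}. \]
\end{lemma}
\begin{proof}
On $X_n$ the function $\omega$ does not involve $c$. Take the Fourier transform in $c$, with dual variable $\zeta$. Then $\omega e^{icBb}$ becomes the measure $\omega(b)\delta_0(\zeta - Bb)$, and $W_2(t)$ becomes the substitution $b \mapsto b - t\zeta$. Transforming back gives
\[ |\det(1 + tB)|^{-1} \, \omega\left( (1+tB)^{-1}b \right) e^{icB_t b}. \]
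Since $1 + tB$ commutes with $A$, the middle factor is $\sgn\det(1+tB) \cdot \omega(b)$.

On $X_V$, replace $B$ by $B + i\epsilon J$ with $\epsilon > 0$, so that $\operatorname{Im}\lrangle{Bv, v} = \epsilon|v|^2$. Then $1 + tB$ is invertible for all real $t$, and $\operatorname{Im}\lrangle{B_t b, b} = \epsilon|v|^2$ for $b = (1+tB)v$. The right hand side $u_t$ is thus a smooth curve in the Schwartz space. It satisfies
\[ \partial_t u_t = -(\Tr B_t + icB_t^2 b) u_t = \tfrac{i}{2}\Box_2 u_t, \]
so $u_t = W_2(t)u_0$. Now let $\epsilon \to 0$.
\end{proof}

\begin{proposition}[Cf.\ W.\ Zhang \cite{Zh14}]\label{prop:flows}
The operators $W_1(t)$ and $W_2(t)$ preserve matching on $(X_n, X'_n)$ and on $(X_{n,0}, X'_{n,0})$. Consequently, so do $\Box_1$ and $\Box_2$.
\end{proposition}
\begin{proof}
Two functions on the second pair match if and only if their tensor products with one nonzero $\varphi \in \Sch(\R)$ match. So it suffices to treat the first pair. The assertion on $\Box_j$ follows by differentiation.

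Consider $W_2(t)$. By Fourier inversion, the measure $\pi_*(\omega f \dd x)$ is determined by the numbers
\[ I(f; \varphi, \beta) := \int \varphi(P_x) \, e^{ic\beta(A)b} \, \omega(x) f(x) \dd x, \]
where $\varphi$ is a bounded Borel function and $\beta \in \R[T]$ has degree $< n$. Suppose $\varphi$ has compact support in the open set of polynomials coprime to $1 + t\beta$. By Lemma \ref{prop:Gaussian}, $I(W_2(t)f; \varphi, \beta)$ is the integral of $\omega f$ against
\[ \varphi(P_x) \det(1 + t\beta(A))^{-1} \exp\left( ic\beta(A)(1 + t\beta(A))^{-1} b \right). \]
This is a bounded Borel function of $\pi(x)$, the same on both sides. Hence $I(W_2(t)f; \varphi, \beta) = I(W_2(t)f'; \varphi, \beta)$ when $f$ and $f'$ match. If the polynomial $1 + t\beta$ is nonzero, the equality extends to all $\varphi$ by dominated convergence. It then extends to all $\beta$ by continuity.

For $W_1(t)$ we follow Zhang's induction on $n$, the case $n = 0$ being trivial. Identify $(x_2, d) \in \mathbf{X}_{n-1} \times \CC$ with the matrix $M = \bigl(\begin{smallmatrix} d & c_2 \\ b_2 & A_2 \end{smallmatrix}\bigr)$. Then $X_{n-1} \times \R = \Mat_n(\R)$ and $X_{V_2} \times \R = \Herm(\CC e_1 \oplus V_2)$, where $e_1$ has norm one. We have
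\[ \Tr M^2 = d^2 + Q_1(x_2) + Q_2(x_2). \]
By the induction hypothesis, the case of $W_2$ and Remark \ref{rem:trace}, the flow $W(t)$ attached to $\Tr M^2$ preserves matching on $(X_{n-1} \times \R, X'_{n-1} \times \R)$.

Fix a sign $\epsilon$ and $\varphi \in C_c(\epsilon\R_{>0})$. The spaces $V$ containing a vector of sign $\epsilon$ are obtained, once each, by multiplying the forms on the spaces $\CC e_1 \oplus V_2$ by $\epsilon$. This does not change the self-adjoint operators. Whenever $\tau := cb$ lies in $\Supp\varphi$, choose $h = h(b, c) \in H$ with
\[ (b, c) = \left( |\tau|^{1/2} e_1, \; \epsilon|\tau|^{1/2} \, \tp{e_1} \right) h . \]
This can be done measurably, with $h^{\pm 1}$ bounded by a polynomial in $(b, c)$. Indeed, put $b_0 := |\tau|^{-1/2} b$. On $X_n$, let the columns of $h^{-1}$ be $b_0$ and an orthonormal basis of $\ker c$. On $X_V$, choose $|\zeta| = 1$ with $\epsilon\lrangle{\zeta b_0, e_1} \geq 0$. The vector $v := e_1 + \zeta b_0$ has $|\lrangle{v, v}| \geq 2$, and we let $h$ be $-\zeta$ times the reflection in $v$.

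For a Schwartz function $f$ on either side, the integral
\[ f_\varphi(M) := \int \eta(h) \, f(h^{-1}Mh, b, c) \, \varphi(cb) \dd(b, c) \]
therefore converges in the Schwartz space, and $(W_1(t)f)_\varphi = W(t) f_\varphi$. The measures are normalized by $\dd x = \dd M \dd(b, c)$.

The point $x = (M, |\tau|^{1/2}e_1, \epsilon|\tau|^{1/2}\,\tp{e_1})$ satisfies $\omega(x) = \omega(x_2)$, as in \eqref{eqn:Lambda-a}. Moreover
\[ P_x = (T - d)P_{x_2} - R_{x_2}, \qquad R_x = \tau P_{x_2}. \]
So $(\tau, d, \pi(x_2))$ are coordinates on the subset $\tau \neq 0$ of $\R^{2n}$. For every bounded Borel function $\psi$ of $(d, \pi(x_2))$, Fubini's theorem gives
\[ \int \varphi(\tau) \, \psi \, \omega f \dd x = \int \psi \, \omega f_\varphi \dd M . \]
Hence $f$ and $f'$ match if and only if $f_\varphi$ and $f'_\varphi$ match for all $\epsilon$ and $\varphi$. The assertion for $W_1(t)$ follows.
\end{proof}

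\section{The moment map and finite-dimensional modules}\label{sec:moment}
Let $n \geq 1$, and let $X$ be $X_{n,0}$ or a component of $X'_{n,0}$, with the Euclidean structure of Example \ref{eg:Euclidean}. For $z = (x, \xi) \in T^* X$, write $x = (A, b, c)$. Let $(A', b', c') \in X$ correspond to the linear form $\xi$ under the invariant bilinear form attached to $Q_1 + Q_2$. For $t = (t_1, t_2) \in \R^2$, put
\[ x_t(z) := (A + t_1 A', \; b + t_2 b', \; c + t_2 c'), \qquad W(t) := W_1(t_1)W_2(t_2). \]
Taking Fourier transforms, one sees that $W(t)$ moves the center of $\phi_z$ to $x_t(z)$. More precisely, there is a scalar $\kappa$ of modulus one such that
\begin{equation}\label{eqn:Galilei}
(W(t)\phi_z)(y) = \kappa \, e^{i\xi \cdot y} \, (W(t)\phi_0)(y - x_t(z)).
\end{equation}

\begin{proposition}\label{prop:escape}
There exist $\delta, \epsilon > 0$ and a finite set $\mathcal{F} \subset \R^2$ such that every $z \in \Gamma_\delta$ satisfies $\dist(x_t(z), \mathcal{N}) \geq 2\epsilon|z|$ for some $t \in \mathcal{F}$.
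\end{proposition}
\begin{proof}
By homogeneity and compactness of the unit sphere, it suffices to prove the following: if $z \in \Gamma_0$ and $x_t(z) \in \mathcal{N}$ for all $t \in \R^2$, then $z = 0$.

The first condition in \eqref{eqn:KN-set} says $\Tr([Y, A]A') + c'Yb - cYb' = 0$ for all $Y \in \mathfrak{gl}_n(\CC)$, that is,
\begin{equation}\label{eqn:ADHM}
[A, A'] = b'c - bc' .
\end{equation}
Put $M := A + t_1 A'$. By hypothesis $M$ is nilpotent and $(c + t_2 c')M^k(b + t_2 b') = 0$ for all $t_2$ and $k \geq 0$. Thus $cM^k b$, $c'M^k b'$ and $cM^k b' + c'M^k b$ vanish. By \eqref{eqn:ADHM}, so does
\[ cM^k b' - c'M^k b = \Tr\left( M^k [M, A'] \right). \]
Hence $uM^k v = 0$ for all $u \in \{c, c'\}$ and $v \in \{b, b'\}$.

We claim that $uwv = 0$ for every word $w$ in $A$ and $A'$, and argue by induction on its length $k$. By \eqref{eqn:ADHM}, swapping two adjacent letters changes $uwv$ by products of similar expressions with shorter words. These vanish. So $uwv$ depends only on the number $l$ of letters $A'$, and $\binom{k}{l} uwv$ is the coefficient of $t_1^l$ in $uM^k v = 0$. This proves the claim.

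Swapping two adjacent letters changes $\Tr w$ by expressions of the form $uw'v$, which are zero. As $M$ is nilpotent, the same argument gives $\Tr w = 0$ for all nonempty words. By the first fundamental theorem, all homogeneous invariants of positive degree vanish at $z$. The second condition in \eqref{eqn:KN-set} and Lemma \ref{prop:KN} now give $z = 0$.
\end{proof}

The next result is a finite-dimensional form of the uncertainty principle of \cite{Ai13}. Since \eqref{eqn:ADHM} defines a Gieseker variety, it is also related to Losev's classification of finite-dimensional modules over the quantizations of these varieties \cite{Lo18}. We give a direct proof.

\begin{proposition}\label{prop:no-finite}
Let $\mathcal{L}$ be a finite-dimensional space of invariant tempered distributions on $X$. Suppose it is stable under $\Box_1$, $\Box_2$ and multiplication by $cb$ and $cAb$. Then $\mathcal{L} = 0$.
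\end{proposition}
\begin{proof}
We compute with differential operators having complex polynomial coefficients. For $Y \in \mathfrak{gl}_n(\CC)$, let $\alpha_Y$, $\beta_Y$, $\gamma_Y$ be the vector fields which move $A$, $b$, $c$ in the directions $[Y, A]$, $Yb$, $cY$ respectively. Put
\[ S_Y := \beta_Y + \gamma_Y, \qquad D_Y := \beta_Y - \gamma_Y . \]
Invariance means that $\alpha_Y + D_Y$ kills $\mathcal{L}$. From $[\beta_Y, \beta_{Y'}] = -\beta_{[Y, Y']}$ and $[\gamma_Y, \gamma_{Y'}] = \gamma_{[Y, Y']}$ we get $[S_Y, S_{Y'}] = -D_{[Y, Y']}$.

Choose a basis $(Y_k)$ of $\mathfrak{sl}_n(\CC)$ which is orthonormal for the trace form. Write $A = \sum_k x_k Y_k$ and $\partial_k := \partial/\partial x_k$, and abbreviate the subscript $Y_k$ to $k$. The space $\mathcal{L}$ is stable under
\[ K := \tfrac{1}{2}[\Box_2, cAb] = \sum_k x_k S_k, \qquad L := \tfrac{1}{2}[\Box_1, K] = \sum_k \partial_k S_k . \]
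By the invariance of the trace form,
\[ [L, K] = \sum_k S_k^2 + \sum_{k, l} x_l \partial_k [S_k, S_l] = \sum_k S_k^2 + \sum_k D_k \alpha_k . \]
On $\mathcal{L}$ this equals $\sum_k (S_k^2 - D_k^2) = 4\sum_k \beta_k\gamma_k$.

Let $I$ be the identity matrix. The operators
\[ \mathsf{e} := cb, \qquad \mathsf{f} := -\tfrac{1}{2}\Box_2, \qquad \mathsf{h} := [\mathsf{e}, \mathsf{f}] = \beta_I + \gamma_I + n \]
form an $\mathfrak{sl}_2$-triple acting on $\mathcal{L}$. The identity $\sum_k (Y_k)_{ij}(Y_k)_{pq} = \delta_{iq}\delta_{jp} - \frac{1}{n}\delta_{ij}\delta_{pq}$ gives $\sum_k \beta_k\gamma_k = -\mathsf{e}\mathsf{f} - \frac{1}{n}\beta_I\gamma_I$. As $\beta_I - \gamma_I$ kills $\mathcal{L}$, we conclude that
\[ [L, K] = -4\,\mathsf{e}\mathsf{f} - \tfrac{1}{n}(\mathsf{h} - n)^2 \qquad \text{on } \mathcal{L}. \]
This includes the case $n = 1$, where $K = L = 0$. Now take traces on $\mathcal{L}$. Since $\Tr\mathsf{h} = 0$, we find
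\[ 0 = 4\Tr(\mathsf{e}\mathsf{f}) + \tfrac{1}{n}\Tr(\mathsf{h}^2) + n \dim\mathcal{L}. \]
On a finite-dimensional $\mathfrak{sl}_2$-module, $\mathsf{e}\mathsf{f}$ and $\mathsf{h}^2$ have non-negative eigenvalues. Hence $\mathcal{L} = 0$.
\end{proof}

\section{Transfer: the case of Lie algebras}\label{sec:proof}

\begin{theorem}\label{prop:Lie}
Transfer holds for every pair in the sense of \S\ref{sec:orbital}. Moreover, compactly supported smooth functions have compactly supported transfers.
\end{theorem}
\begin{proof}
By Lemma \ref{prop:product}, Remark \ref{rem:trace} and Corollary \ref{prop:compact-transfer}, it suffices to prove that transfer holds for $(X_{n,0}, X'_{n,0})$. We use induction on $n \geq 1$, so that Proposition \ref{prop:descent} is available.

Let $X$ be $X_{n,0}$ or a component of $X'_{n,0}$. In the second case, functions on $X$ are extended by zero to the other components. Let $E$ be the Fr\'echet space of matching couples $(f, f')$, with $f \in \Sch(X)$ and $f'$ a Schwartz function on the opposite side. Put $\Phi(f, f') := f$. We must show that $\Phi$ is surjective.

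We verify the hypotheses of Theorem \ref{prop:closed-range}. Since $\omega$, $\pi$ and $\dd x$ are $H^\circ$-invariant, every element in the closure of $\mathfrak{h}\Sch(X)$ matches $0$, and so lies in $\Image\Phi$.

Take $\delta$, $\epsilon$ and $\mathcal{F}$ from Proposition \ref{prop:escape}, and let $z \in \Gamma_\delta$. If $|z| \leq 1$, put $r_z := \phi_z$. Otherwise choose $t \in \mathcal{F}$ with $\dist(x_t(z), \mathcal{N}) \geq 2\epsilon|z|$. Fix $\chi \in C^\infty_c(X)$, supported in $\{|y| \leq \epsilon\}$ and equal to $1$ on $\{|y| \leq \epsilon/2\}$. Define
\[ g_z(y) := \chi\left( \frac{y - x_t(z)}{|z|} \right) (W(t)\phi_z)(y), \qquad r_z := W(-t)\left( W(t)\phi_z - g_z \right). \]
On the support of $W(t)\phi_z - g_z$ we have $|y| + |z| \ll |y - x_t(z)|$. As $W(t)\phi_0$ is a Schwartz function and $\mathcal{F}$ is finite, \eqref{eqn:Galilei} shows that the family $(r_z)$ is bounded in $\Sch(X)$.

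It remains to lift $\phi_z - r_z = W(-t)g_z$ to $E$ with polynomial bounds. The rescaled functions $\tilde{g}_z(y) := g_z(|z|y)$ are all supported in one compact set $C \subset X \smallsetminus \mathcal{N}$. By \eqref{eqn:Galilei}, each of their $C^k$-norms is bounded by a polynomial in $|z|$. According to Proposition \ref{prop:descent}, $\Phi$ induces a surjection of Fr\'echet spaces
\[ \{ (f, f') \in E : \Supp f \subset C \} \longrightarrow \{ f \in \Sch(X) : \Supp f \subset C \}. \]
By the open mapping theorem, for any given continuous semi-norm $p_1$ on $E$, there are lifts $\tilde{v}_z$ of $\tilde{g}_z$ with $p_1(\tilde{v}_z)$ bounded by a polynomial in $|z|$.

Dilate both components of $\tilde{v}_z$ by $|z|$, and then apply $W(-t)$. By Proposition \ref{prop:flows} the result $v_z$ lies in $E$, and $\Phi(v_z) = \phi_z - r_z$. Given a continuous semi-norm $p$ on $E$, one can choose $p_1$ and $m$ in advance so that these two operations give $p(v_z) \leq |z|^m p_1(\tilde{v}_z)$. Thus $p(v_z)$ has polynomial growth.

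Theorem \ref{prop:closed-range} now shows that $\Image\Phi$ is closed, with a finite-dimensional annihilator $\mathcal{L}$ consisting of invariant distributions. The image is stable under multiplication by $cb$ and $cAb$, and under $\Box_1$ and $\Box_2$ by Proposition \ref{prop:flows}. These operators are their own transposes, so they preserve $\mathcal{L}$. Proposition \ref{prop:no-finite} gives $\mathcal{L} = 0$, and $\Phi$ is surjective.
\end{proof}

\section{Transfer: the case of groups}\label{sec:groups}
We pass to the groups by Cayley transforms, as in \cite{Zh14, Xu19}. Three properties of Schwartz functions on real algebraic manifolds will be used; see \cite[\S\S 4--5]{AG08}.
\begin{itemize}
\item Restriction to a closed algebraic submanifold maps the Schwartz space onto the Schwartz space.
\item A Schwartz function on a Zariski-open subset extends by zero to a Schwartz function.
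\item Given a finite Zariski-open covering, every Schwartz function is a sum of such extensions.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{prop:main}]
The case (L) is contained in Theorem \ref{prop:Lie}. In the case (B), take the pair $(X, X') := (X_n \times \R, X'_n \times \R)$, whose points are matrices $M = \bigl(\begin{smallmatrix} A & b \\ c & d \end{smallmatrix}\bigr)$, and put $m := n+1$ and $v := e$. In the case (FJ), take $(X, X') := (X_n, X'_n)$, and put $M := A$, $m := n$ and $v := b$. Let $\Delta$ be the invariant polynomial $\det(M^2 + 1)$.

For $|\zeta| = 1$, let $Z_\zeta \subset Z$ and $Z'_\zeta \subset Z'$ be the open subsets on which the $m \times m$ matrix $s$ does not have the eigenvalue $\zeta$. Any $m+1$ values of $\zeta$ give coverings. The formulas
\[ s = \zeta(M + i)(M - i)^{-1}, \qquad M = i(s + \zeta)(s - \zeta)^{-1} \]
identify $Z_\zeta$ and $Z'_\zeta$ with the subsets $\{\Delta \neq 0\}$ of $X$ and $X'$. They commute with conjugation by $\GL_n(\CC)$. Since $s = \zeta + 2i\zeta(M - i)^{-1}$, column operations give
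\[ \det(v, sv, \ldots, s^{m-1}v) = \pm(2i\zeta)^{m(m-1)/2} \det(M - i)^{1-m} \, \Lambda(A, b, c). \]
Together with the analogous formula for rows, this shows that regular semisimple points correspond. It also shows that $\Omega = \rho\omega$, where $\rho$ is a constant times $\mu(\det(M - i))^{1-m}$. Multiplication by $\rho^{\pm 1}$ preserves both $\Sch$ and $C^\infty_c$ on $\{\Delta \neq 0\}$. We are thus reduced to finding transfers between functions on the subsets $\{\Delta \neq 0\}$ of $X$ and $X'$.

For $C^\infty_c$ this is Theorem \ref{prop:Lie} together with Corollary \ref{prop:compact-transfer}. For $\Sch$, embed $\{\Delta \neq 0\}$ as a closed submanifold of $X \times \R$, or of $X' \times \R$, by $x \mapsto (x, \Delta(x)^{-1})$. A Schwartz function on it has the form $f(x) = F(x, \Delta(x)^{-1})$ with $F$ a Schwartz function. By Theorem \ref{prop:Lie}, $F$ has a transfer $F'$, and their orbital integrals agree for every value of the last variable. Since $\Delta$ factors through $\pi$, the function $f'(x) := F'(x, \Delta(x)^{-1})$ matches $f$.
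\end{proof}

\begin{remark}
The comparison (B) is often stated for functions on $\GL_n(\CC) \times \GL_{n+1}(\CC)$ and on the groups $\U(V) \times \U(V \oplus \CC e)$. Their orbital integrals factor through integration along the fibers of the natural submersions onto $Z$ and $Z_V$, after a twist by a unitary character; see \cite[\S 2]{Zh14} and \cite{Xu19}. These integrations are surjective on test functions, so that statement is equivalent to ours. The transfer factor used there differs from ours by a power of $\mu(\det s)$ and by transposition, neither of which affects the theorem.
\end{remark}

In each of the three cases, let $\mathcal{O}(Z)$ be the quotient of $\Sch(Z)$ by the closed subspace of functions whose regular semisimple orbital integrals all vanish. Define $\mathcal{O}(Z')$ likewise. The dual of $\mathcal{O}(Z)$ is the weak closure of the span of these orbital integrals among the tempered distributions.

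\begin{corollary}\label{prop:distributions}
Matching defines an isomorphism of Fr\'echet spaces $\mathcal{O}(Z) \simeq \mathcal{O}(Z')$. Hence every $\Theta$ in the dual of $\mathcal{O}(Z)$ determines a unique $\Theta'$ in the dual of $\mathcal{O}(Z')$ such that $\Theta(f) = \Theta'(f')$ for all matching $f$ and $f'$, and conversely.
\end{corollary}
\begin{proof}
The regular semisimple orbits on the two sides are in bijection, by Lemma \ref{prop:orbits} and the Cayley transforms. By Theorem \ref{prop:main}, matching therefore defines a linear bijection $\mathcal{O}(Z) \to \mathcal{O}(Z')$. Its graph is closed because each orbital integral is continuous. Apply the closed graph theorem.
\end{proof}

\begin{example}
In the case (B), let $f'$ be the constant function $1$ on the compact group $\U(n+1)$, extended by zero to the other components of $Z'$. Its transfers are the \emph{Gaussian test functions} of \cite{RSZ20}. Schwartz functions of this kind were obtained in \cite{BLZZ21}. Theorem \ref{prop:main} provides one with compact support.
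\end{example}

\end{document}
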